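\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title[The noise of the disorder]{The noise of the disorder: non-equilibrium
fluctuations for a gradient system in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hydrodynamic limit and the equilibrium fluctuations of a zero-range process among
random conductances are known to depend on the environment only through the homogenized
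matrix.

We prove that this fails for the fluctuations out of equilibrium, and we find their limit
in every dimension. For independent conductances with a regular law, the density field
converges to the solution of the linearized hydrodynamic equation driven by two independent
noises: the usual space-time white noise, and a time-independent, matrix-valued white noise
created by the disorder. When the field is centered at its quenched mean only the first
noise remains, and this holds for almost every realization of any stationary, ergodic and
elliptic environment.
\end{abstract}

\maketitle

\section{Introduction}

Attach a random conductance to each bond of a $d$-dimensional discrete torus of side $N$,
and let particles move on it according to the following rule. A site holding $k$ particles
sends one of them across an adjacent bond at a rate equal to $g(k)$ times the conductance
of that bond. The conductances are sampled once and do not change. They form the
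\emph{random environment}, and the particle system is the zero-range process in that
environment.

Gon\c{c}alves and Jara \cite{GJ} asked how the environment affects the scaling limits of
this system. They proved that the density follows the equation
$\partial_t\rho=\nabla\cdot A\nabla\phi(\rho)$, and that the equilibrium fluctuations are
given by an Ornstein--Uhlenbeck process. In both limits the only trace of the disorder is
the deterministic homogenized matrix $A$. The aim of this article is to answer the same
question for the central limit theorem out of equilibrium, where the answer is different.
We show that, in every dimension, the density fluctuation field converges to the solution of
\begin{equation}\label{spde}
\partial_t\mc X=\nabla\cdot A\nabla\big(\phi'(\rho)\mc X\big)
+\nabla\cdot\big(\sqrt{2\phi(\rho)A}\,\xi\big)
+\nabla\cdot\big(\Xi\,\nabla\phi(\rho)\big).
\end{equation}
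Here $\xi$ is a space-time white noise, and the first two terms are those predicted by
fluctuating hydrodynamics. In the third term $\Xi$ is a matrix-valued white noise in space
which does not depend on time. This term vanishes in equilibrium. It contributes whenever
the profile is not constant, and in that case no deterministic centering gives a quenched
central limit theorem. We also prove that, centered at its quenched mean, the field
converges for almost every environment to the solution of \eqref{spde} without the third
term.

Hydrodynamic limits in random media have been obtained for several models, see
\cite{FM,Qua,GJ,Fag}, and equilibrium fluctuations in \cite{GJ,FSV}. Out of equilibrium,
Jara and Landim \cite{JL} proved a quenched central limit theorem for the one-dimensional
exclusion process with bond disorder, whose hydrodynamic equation is linear. For non-linear
equations the problem is hard even without disorder. It was solved for one-dimensional
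models in \cite{FPV,CY}, and for exclusion dynamics in $d\le3$ by Jara and Menezes
\cite{JM} and by Landim and Sethuraman \cite{LS}. The last two works rest on a bound
$o(N^{d/2})$ for the entropy with respect to a local equilibrium measure. They center the
field at the hydrodynamic solution and allow more general initial laws than we do. We start
from a local equilibrium and center at the mean.

A static white noise is known to govern the fluctuations of linear elliptic equations with
random coefficients, by the work of Gu and Mourrat \cite{GM} and of Duerinckx, Gloria and
Otto \cite{DGO}. That theory does not apply here, because the quenched mean density of the
zero-range process solves no closed equation. Nor can one replace it by the solution of a
non-linear equation with random coefficients, unless the error is controlled at the scale
$N^{-d/2}$.

Our proof uses two linear equations whose coefficient is read from the trajectory of the
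particles. One runs backward in time and describes a second class particle. The other runs
forward and gives the local fugacity. The martingale part of the density field, and the
derivative of its quenched mean with respect to a conductance, are expressed exactly in
terms of the two solutions. These solutions obey estimates which hold for \emph{every}
trajectory. Thanks to these estimates, their homogenization can be deduced from the
hydrodynamic limit itself, applied to slightly perturbed initial data. No rate of
convergence in the hydrodynamic limit is needed, which is why the dimension plays no role.

Several ideas are borrowed. Corrected test functions come from \cite{GJ,JL}. The
description of fluctuations by a walk in a dynamic environment is in the spirit of the
Helffer--Sj\"ostrand representation, as used in equilibrium in \cite{NS,GOS}. The parabolic
estimates are lattice versions of the duality estimates of \cite{PS,CDF}. The martingale
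decomposition with respect to the conductances follows the treatment of the effective
conductance by Biskup, Salvi and Wolff \cite{BSW}. We also use the large-scale Lipschitz
estimate of Armstrong and Dario \cite{AD}.

Section \ref{s2} contains the definitions and the results. Section \ref{s3} treats the
fluctuations due to the dynamics and Section \ref{s4} those due to the disorder. Both rely
on a homogenization theorem for second class particles, whose proof is deferred to Section
\ref{s5}. Auxiliary facts on the process and the analytic estimates are collected in the
Appendix.

\section{Notations and results}\label{s2}

\subsection{The zero-range process}
Let $\bb T^d=\bb R^d/\bb Z^d$ and, for $N\ge8$, let $\bb T_N^d=\{0,\dots,N-1\}^d$ with
periodic boundary conditions. A function $G$ on $\bb T^d$ is identified with the function
$x\mapsto G(x/N)$ on $\bb T_N^d$. Integrals with no indicated domain are over $\bb T^d$.

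A bond is a pair $b=(x,i)\in\bb Z^d\times\{1,\dots,d\}$, and it joins $x$ to $x+e_i$. The
set $\bb B_N$ of bonds with $x\in\bb T^d_N$ is identified with the set of edges of the
discrete torus. Fix $\kappa\in(0,1)$. An environment is a family $\omega=(\omega_b)$ with
values in $[\kappa,\kappa^{-1}]$. We write $\omega_{xy}$ for the conductance between two
neighbors $x\sim y$ of $\bb T_N^d$.

Let $g:\bb N_0\to\bb R_+$ satisfy
\begin{equation}\label{hypg}
g(0)=0,\qquad \kappa\le\gamma(k):=g(k+1)-g(k)\le\kappa^{-1}\quad\text{for all }k\ge0.
\end{equation}
The zero-range process $\eta_t$ is the Markov chain on $\bb N_0^{\bb T_N^d}$ with generator
\[
\mc L_NF(\eta)=N^2\sum_{x}\sum_{y\sim x}\omega_{xy}\,g(\eta(x))
\big[F(\eta-\delta_x+\delta_y)-F(\eta)\big],
\]
where $\delta_x$ is the configuration with one particle at $x$. We observe it on a fixed
interval $[0,T]$.

For $\beta>0$ let $\nu_\beta$ be the probability measure on $\bb N_0$ proportional to
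$\beta^k/g(k)!$, where $g(k)!=g(1)\cdots g(k)$. Products of copies of $\nu_\beta$ are
reversible. Let $\phi(\rho)$ be the value of $\beta$ for which the mean is $\rho$, and let
$\chi(\rho)$ be the corresponding variance. The function $\phi$ is smooth and
$\phi'=\phi/\chi\in[\kappa,\kappa^{-1}]$.

\subsection{The random environment}
For functions on $\bb T_N^d$ let $\<f,h\>=N^{-d}\sum_xf(x)h(x)$, and let $\|\cdot\|_q$ be
the $L^q$ norm for the uniform probability measure. For $b=(x,i)$ put
$\nabla_bf=N[f(x+e_i)-f(x)]$, and define
\[
L_Nf(x)=N^2\sum_{y\sim x}\omega_{xy}[f(y)-f(x)],\qquad
\mc E(f)=\<f,-L_Nf\>=\frac1{N^d}\sum_{b\in\bb B_N}\omega_b(\nabla_bf)^2 .
\]
Given a symmetric positive definite matrix $A$, write $\mc A=\nabla\cdot A\nabla$. As in
\cite{GJ}, the corrected version of $G\in C^\infty(\bb T^d)$ is the solution $G^N$ of
\[
G^N-L_NG^N=G-\mc AG .
\]

\begin{definition}
The environment $\omega$ admits homogenization with matrix $A$ if $\|G^N-G\|_2\to0$ for
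every $G\in C^\infty(\bb T^d)$.
\end{definition}

By the maximum principle, in any environment,
\begin{equation}\label{corr}
\|G^N\|_\infty+\|L_NG^N\|_\infty+\mc E(G^N)^{1/2}\le C\|G\|_{C^2}.
\end{equation}
If $\omega$ admits homogenization, then also $\|L_NG^N-\mc AG\|_2\to0$. Throughout, constants
$C$ do not depend on $N$, on $\omega$, or on the trajectory of the process.

Let $P$ be a law on environments which is stationary and ergodic under the shifts $\tau_x$,
and let $E$ be its expectation. Let $\mc P$ be the closure in $L^2(P)^d$ of the set of
vectors $(h\circ\tau_{e_i}-h)_{i\le d}$, with $h$ bounded and local. Let
$\psi^j$ minimize $\sum_iE[\omega_{(0,i)}\psi_i^2]$ over $\psi\in e_j+\mc P$, and define
\[
\Psi_{(x,i)}=(\psi_i^j\circ\tau_x)_{j\le d}\in\bb R^d,\qquad
A=\sum_{i=1}^dE\big[\omega_{(0,i)}\Psi_{(0,i)}\otimes\Psi_{(0,i)}\big].
\]
Thus $\Psi_b$ is the increment of the harmonic coordinates along $b$. It is classical that
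$P$-almost every $\omega$ admits homogenization with this matrix; see \cite{PR} and
\cite[Proposition 2.1]{GJ}.

To describe the fluctuations created by the disorder we assume more.

\smallskip
\noindent\textbf{(P)} \emph{The conductances are independent, with a common law $\pi$ on
$[\kappa,\kappa^{-1}]$ which has a density and satisfies the Poincar\'e inequality
$\Var_\pi(F)\le C\int(F')^2d\pi$ for $F\in C^1$.}
\smallskip

Any density which is supported on an interval and bounded there away from $0$ and $\infty$
is allowed. There is no restriction on the strength of the disorder.

For a continuous function $F$, let $IF$ be the primitive of $F$ with $\pi$-mean zero. By
(P), $I$ extends to a bounded operator on $L^2(\pi)$. Let $I_b$ be the bounded operator on
$L^2(P)$ which acts as $I$ on the variable $\omega_b$. Order the bonds lexicographically and
let $\mc F_b=\sigma(\omega_{b'}:b'\le b)$ and $\mc F_{b-}=\sigma(\omega_{b'}:b'<b)$. Since
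$\Psi_b\in L^4(P)$ by Lemma \ref{twoscale}, we may define the random symmetric matrices
\[
D_b=I_b\,E\big[\Psi_b\otimes\Psi_b\,\big|\,\mc F_b\big].
\]
They are square integrable, $D_b$ is $\mc F_b$-measurable, $E[D_b|\mc F_{b-}]=0$ and
$D_{(x,i)}=D_{(0,i)}\circ\tau_x$. With the notation $K:D=\sum_{jk}K_{jk}D_{jk}$, let
\begin{equation}\label{Q}
\mc Q(K,K')=\sum_{i=1}^dE\big[(K:D_{(0,i)})(K':D_{(0,i)})\big].
\end{equation}
This is the covariance of the noise $\Xi$. In $d=1$ one has $\Psi_b=A/\omega_b$ and
$\mc Q(1,1)=A^4\Var(1/\omega_b)$.

\subsection{Hydrodynamic limit}
Let $\rho_0:\bb T^d\to(0,\infty)$ be smooth. The equation
\begin{equation}\label{pde}
\partial_t\rho=\mc A\phi(\rho)
\end{equation}
has a unique smooth positive solution $\rho_t$ starting from $\rho_0$, see \cite{LSU}. We
write $\alpha_t=\phi(\rho_t)$ for the fugacity. We use the following result of
Gon\c{c}alves and Jara.

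\begin{proposition}\label{hydro}
Let $\omega$ admit homogenization. Suppose that the laws of $\eta_0$ are stochastically
dominated by the product of copies of some fixed $\nu_\beta$, and that
$\<G,\eta_0\>\to\int G\rho_0$ in probability for every continuous $G$. Then, for every
continuous $\psi$ on $[0,T]\times\bb T^d$ and every $t\le T$,
\[
\bb E\Big|\<\psi_t,\eta_t\>-\int\psi_t\rho_t\Big|^2\to0,\qquad
\int_0^T\bb E\Big|\<\psi_s,g(\eta_s)\>-\int\psi_s\alpha_s\Big|^2ds\to0 .
\]
\end{proposition}

For convergence in probability, the first limit is \cite[Theorem 2.4]{GJ}, and the second
follows from it and the replacement lemma \cite[Proposition 3.2]{GJ}. The torus has side $2$
there, which is immaterial. The entropy bound required in \cite{GJ}, and the moment bounds
which give convergence in mean square, follow from the domination; see Appendix
\ref{A2}.

\subsection{Non-equilibrium fluctuations}
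From now on $\bb P_\omega$ is the law of the process in the environment $\omega$, started
from the local equilibrium $\mu_N=\bigotimes_x\nu_{\alpha_0(x/N)}$, and $\bb E_\omega$ is its
expectation. For $G\in C^\infty(\bb T^d)$ define
\begin{align*}
\mc Y_t^N(G)&=N^{d/2}\big(\<G,\eta_t\>-\bb E_\omega\<G,\eta_t\>\big),\\
\mc Z_t^N(G)&=N^{d/2}\big(\bb E_\omega\<G,\eta_t\>-E\,\bb E_\omega\<G,\eta_t\>\big).
\end{align*}
Their sum $\mc X^N=\mc Y^N+\mc Z^N$ is the density fluctuation field with a deterministic
centering.

For $s\le t$ let $S_{s,t}G=H_s$, where
\begin{equation}\label{back}
\partial_sH_s+\phi'(\rho_s)\mc AH_s=0,\qquad H_t=G,
\end{equation}
and define the matrix-valued function
\[
K_{t,G}=\int_0^t\nabla\alpha_s\otimes\nabla S_{s,t}G\,ds .
\]
Let $\mc Y$ and $\mc Z$ be independent centered Gaussian fields with covariances
\begin{align}
\Cov\big(\mc Y_t(G),\mc Y_{t'}(G')\big)&=\int\chi(\rho_0)\,S_{0,t}G\,S_{0,t'}G'\notag\\
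&\quad+2\int_0^{t\wedge t'}\!\!\int\alpha_s\,\nabla S_{s,t}G\cdot A\nabla S_{s,t'}G'\,ds,
\label{covY}\\
\Cov\big(\mc Z_t(G),\mc Z_{t'}(G')\big)&=\int\mc Q(K_{t,G},K_{t',G'}).\label{covZ}
\end{align}
By Duhamel's formula, $\mc X=\mc Y+\mc Z$ is the solution of \eqref{spde} when $\mc X_0$,
$\xi$ and $\Xi$ are independent, $\mc X_0$ is a white noise of variance $\chi(\rho_0)$, and
$\Xi$ is a white noise on $\bb T^d$ of covariance $\mc Q$.

Convergence of fields will mean convergence in law of the vectors obtained by evaluating
them at finitely many pairs $(t_k,G_k)$. Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge1$, and assume \eqref{hypg} and {\rm(P)}. Under the annealed law
$P(d\omega)\bb P_\omega$, the pair $(\mc Y^N,\mc Z^N)$ converges to $(\mc Y,\mc Z)$. In
particular, $\mc X^N$ converges to the solution of \eqref{spde}.
\end{theorem}

It follows at once from the next two theorems, by conditioning on $\omega$ in the joint
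characteristic function.

\begin{theorem}\label{quenched}
Assume \eqref{hypg}. If $\omega$ admits homogenization, then $\mc Y^N$ converges to $\mc Y$
under $\bb P_\omega$. In particular this holds for almost every $\omega$ when $P$ is
stationary and ergodic.
\end{theorem}

\begin{theorem}\label{disorder}
Assume \eqref{hypg} and {\rm(P)}. For every $t$ and $G$,
\begin{equation}\label{strong}
\lim_{N\to\infty}E\Big[\Big(\mc Z_t^N(G)
+\frac1{N^{d/2}}\sum_{b=(x,i)\in\bb B_N}K_{t,G}(x/N):D_b\Big)^2\Big]=0 .
\end{equation}
Moreover, $\mc Z^N$ converges to $\mc Z$ under $P$.
\end{theorem}

The new term is always present out of equilibrium.

\begin{corollary}\label{cor}
Assume \eqref{hypg} and {\rm(P)}. There is $c=c(d,\pi)>0$ such that
\[
\Var\mc Z_t(G)\ge c\,t^2\Big(\int G\,\partial_t\rho_t\Big)^2 .
\]
If the right side is positive, there is no deterministic sequence $c_N$ such that
$N^{d/2}\<G,\eta_t\>-c_N$ converges in law under $\bb P_\omega$ for almost every $\omega$.
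\end{corollary}

Note that $\partial_t\rho_t$ vanishes identically only if $\rho_t$ is constant. We do not
treat laws $\pi$ with atoms in Theorem \ref{disorder}, and we do not estimate the
deterministic difference between $E\,\bb E_\omega\<G,\eta_t\>$ and $\int G\rho_t$.

\section{Proof of Theorem \ref{quenched}}\label{s3}

Fix $t\in(0,T]$ and a smooth $G$, and put $H_s=S_{s,t}G$. Given a trajectory of the process,
define $v$ and $w$ on $[0,t]\times\bb T_N^d$ by
\begin{align}
\partial_sv_s(x)+\gamma(\eta_s(x))L_Nv_s(x)&=0,& v_t&=G,\label{v}\\
\partial_sw_s(x)-\gamma(\eta_s(x))L_Nw_s(x)&=0,& w_0&=\alpha_0.\label{w}
\end{align}
The function $v_s$ depends on the trajectory after time $s$, and $w_s$ on the trajectory
before time $s$. By Lemma \ref{parabolic}(i), for every trajectory and for $z=v$ or $z=w$,
\begin{equation}\label{apriori}
\sup_{s\le t}\big\{\|z_s\|_\infty+\mc E(z_s)\big\}+\int_0^t\|L_Nz_s\|_2^2\,ds\le C .
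\end{equation}
Let $U_s(\eta)=N^d\,\bb E_\omega[\<G,\eta_t\>\,|\,\eta_s=\eta]$. The next lemma explains the
role of $v$ and $w$.

\begin{lemma}\label{repr}
For $s\le t$, $x\in\bb T^d_N$ and any bounded function $F$,
\begin{align}
U_s(\eta_s+\delta_x)-U_s(\eta_s)&=\bb E_\omega\big[v_s(x)\,\big|\,\eta_r,\ r\le s\big],
\label{repv}\\
\bb E_\omega\big[g(\eta_s(x))F(\eta_s-\delta_x)\big]&=\bb E_\omega\big[w_s(x)F(\eta_s)\big].
\label{repw}
\end{align}
\end{lemma}

\begin{proof}
Add a second class particle $X$ at the site $x$ at time $s$, as in Appendix \ref{A1}. Given
the trajectory of $\eta$, the expectation of $G(X_t)$ is $v_s(x)$, because \eqref{v} is the
backward equation of $X$. Together with the Markov property this gives \eqref{repv}.

The $\sigma$-finite measure $\nu(\eta)=\prod_x1/g(\eta(x))!$ is reversible, and
$g(\eta(x)+1)\nu(\eta+\delta_x)=\nu(\eta)$. Let $f_s\nu$ be the law of $\eta_s$. The left side
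of \eqref{repw} is then $\sum_\eta\nu(\eta)f_s(\eta+\delta_x)F(\eta)$. Let $\mathbf E_\eta$
denote expectation for a zero-range process $\zeta$ started from $\eta$. By reversibility
$f_s(\eta)=\mathbf E_\eta f_0(\zeta_s)$, and by the form of $\mu_N$ we have
$f_0(\eta+\delta_x)=\alpha_0(x)f_0(\eta)$. Adding to $\zeta$ a second class particle started
at $x$, we get
\begin{equation}\label{fs}
f_s(\eta+\delta_x)=\mathbf E_\eta\big[f_0(\zeta_s)\alpha_0(X_s)\big]
=\mathbf E_\eta\big[f_0(\zeta_s)z_0(x)\big],
\end{equation}
where $\partial_rz+\gamma(\zeta_r)L_Nz=0$ and $z_s=\alpha_0$. Now start $\zeta$ from $\nu$ and
weight its law by $f_0(\zeta_s)$. By reversibility, the path $(\zeta_{s-r})_{r\le s}$ has the
law of $(\eta_r)_{r\le s}$ under $\bb P_\omega$. In this correspondence $\zeta_0$ becomes
$\eta_s$ and $z_0$ becomes $w_s$, which proves \eqref{repw}.
\end{proof}

The following theorem takes the place of the Boltzmann--Gibbs principle. It is proved in
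Section \ref{s5}. Recall that $H_s^N$ and $\alpha_s^N$ are the corrected versions of $H_s$ and
$\alpha_s$.

\begin{theorem}\label{key}
If $\omega$ admits homogenization, then $\bb E_\omega\|v_s-H_s\|_2^2\to0$ for every $s\le t$,
and
\[
\lim_{N\to\infty}\bb E_\omega\int_0^t
\big\{\mc E(v_s-H_s^N)+\mc E(w_s-\alpha_s^N)\big\}\,ds=0 .
\]
\end{theorem}

We first use it to replace $\mc Y^N$ by an explicit martingale. For a bounded deterministic
function $h_s(x)$, let $M_t(h)$ be the compensated sum of the quantities $h_s(y)-h_s(x)$ over
the jumps $x\to y$ at times $s\le t$. Its predictable quadratic variation is
\begin{equation}\label{qv}
N^d\int_0^t\big\<g(\eta_s),L_N(h_s^2)-2h_sL_Nh_s\big\>\,ds ,
\end{equation}
whose expectation is at most $CN^d\int_0^t\mc E(h_s)ds$. On an interval where $h$ is smooth in
time, Dynkin's formula reads
\begin{equation}\label{dynkin}
d\<h_s,\eta_s\>=\big\{\<\partial_sh_s,\eta_s\>+\<L_Nh_s,g(\eta_s)\>\big\}ds+N^{-d}dM_s(h).
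\end{equation}

\begin{lemma}\label{linear}
As $N\to\infty$,
\[
\mc Y_t^N(G)-\mc Y_0^N(H_0)-N^{-d/2}M_t(H^N)\to0\quad\text{in }L^2(\bb P_\omega).
\]
\end{lemma}

\begin{proof}
We have
\[
N^{d/2}\mc Y_t^N(G)=\big[U_0(\eta_0)-\bb E_\omega U_0(\eta_0)\big]
+\big[U_t(\eta_t)-U_0(\eta_0)\big].
\]
By the Poincar\'e inequality \eqref{poincare}, formula \eqref{repv} and Jensen's inequality,
\[
\Var_{\mu_N}\big(U_0(\eta)-N^d\<H_0,\eta\>\big)\le CN^d\,\bb E_\omega\|v_0-H_0\|_2^2=o(N^d).
\]
Put $r_s(x,\eta)=U_s(\eta+\delta_x)-U_s(\eta)-H_s^N(x)$. The process
$U_s(\eta_s)-U_0(\eta_0)-M_s(H^N)$ is a martingale. When a particle of the configuration $\eta$
jumps from $x$ to $y$, it changes by $r_s(y,\eta-\delta_x)-r_s(x,\eta-\delta_x)$. By
\eqref{repw}, its second moment at time $t$ is
\[
\bb E_\omega\int_0^tN^2\sum_x\sum_{y\sim x}\omega_{xy}\,w_s(x)
\big[r_s(y,\eta_s)-r_s(x,\eta_s)\big]^2ds .
\]
Since $w$ is bounded, \eqref{repv} and Jensen's inequality bound this expression by
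$CN^d\,\bb E_\omega\int_0^t\mc E(v_s-H_s^N)ds$, which is $o(N^d)$.
\end{proof}

Now take $t_1,\dots,t_n$ and $G_1,\dots,G_n$, and for the rest of this section let
$H_s=\sum_k\mathbf 1_{\{s\le t_k\}}S_{s,t_k}G_k$. By Lemma \ref{linear},
$\sum_k\mc Y^N_{t_k}(G_k)$ has the same limit in law as
\begin{equation}\label{sum}
\mc Y_0^N(H_0)+N^{-d/2}M_T(H^N).
\end{equation}
The first term is a normalized sum of independent variables with bounded fourth moments. It
converges to a centered Gaussian variable of variance $\int\chi(\rho_0)H_0^2$.

We compute the quadratic variation of the second term on an interval $(s_1,s_2)$ containing
no $t_k$, with one-sided limits of $H$ at the endpoints. Apply \eqref{dynkin} to
$h=(H^N)^2$. By \eqref{corr}, $\mc E(h_s)$ is bounded, so the martingale term tends to $0$ in
$L^2$. Moreover $h_s-H_s^2$ and $\partial_s(h_s-H_s^2)$ are bounded and tend to $0$ in the norm
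$\|\cdot\|_2$, while $\bb E_\omega\|\eta_s\|_2^2\le C$. Proposition \ref{hydro} and \eqref{pde}
give, in $L^1(\bb P_\omega)$,
\begin{align*}
\int_{s_1}^{s_2}\big\<g(\eta_s),L_N\big((H_s^N)^2\big)\big\>\,ds
&\longrightarrow\Big[\int\rho_sH_s^2\Big]_{s_1}^{s_2}
-\int_{s_1}^{s_2}\!\!\int\rho_s\,\partial_s(H_s^2)\,ds\\
&=\int_{s_1}^{s_2}\!\!\int\alpha_s\,\mc A(H_s^2)\,ds .
\end{align*}
Since $\|H_s^NL_NH_s^N-H_s\mc AH_s\|_2\to0$, the same proposition gives
\[
\int_{s_1}^{s_2}\<g(\eta_s),H_s^NL_NH_s^N\>\,ds\longrightarrow
\int_{s_1}^{s_2}\!\!\int\alpha_sH_s\mc AH_s\,ds .
\]
By \eqref{qv}, the predictable quadratic variation of $N^{-d/2}M_t(H^N)$ converges for every
$t$ to $2\int_0^t\int\alpha_s\nabla H_s\cdot A\nabla H_s\,ds$. The jumps of this martingale are
bounded by $CN^{-d/2}$, so the martingale central limit theorem \cite[Theorem 7.1.4]{EK}
applies. The quadratic variation also converges in conditional probability given $\eta_0$,
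outside a set of initial configurations of vanishing measure. Hence the two terms of
\eqref{sum} are asymptotically independent. The limiting variance agrees with \eqref{covY},
and Theorem \ref{quenched} is proved.

\section{Proof of Theorem \ref{disorder}}\label{s4}

We fix $t>0$ and $G$, return to the notation $H_s=S_{s,t}G$, and write $K=K_{t,G}$. For a bond
$b=(x,i)$ we put $K_b=K(x/N)$. The plan is to compute the derivatives of $\mc Z_t^N(G)$ with
respect to the conductances, to find their limit in mean square, and then to integrate.

\begin{lemma}\label{sens}
For $b\in\bb B_N$,
\[
\frac{\partial\mc Z_t^N(G)}{\partial\omega_b}=-\frac{J_b}{N^{d/2}},\qquad\text{where}\quad
J_b=\bb E_\omega\int_0^t\nabla_bw_s\,\nabla_bv_s\,ds .
\]
\end{lemma}

\begin{proof}
Let $x,y$ be the endpoints of $b$. For a fixed number $n$ of particles the state space is
finite, and Duhamel's formula gives
\[
\frac{\partial}{\partial\omega_b}N^d\,\bb E_\omega\<G,\eta_t\>
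=\int_0^t\bb E_\omega\Big[\frac{\partial\mc L_N}{\partial\omega_b}U_s(\eta_s)\Big]ds .
\]
The integrand is bounded by $CN^2n$, so the identity can be averaged over $n$, and the
derivative is continuous in $\omega$. Put $F(\eta)=U_s(\eta+\delta_y)-U_s(\eta+\delta_x)$. Then
\[
\frac{\partial\mc L_N}{\partial\omega_b}U_s(\eta)
=N^2\big[g(\eta(x))F(\eta-\delta_x)-g(\eta(y))F(\eta-\delta_y)\big].
\]
By \eqref{repw} its expectation is $N^2\bb E_\omega[(w_s(x)-w_s(y))F(\eta_s)]$. Since $w_s$ is
determined by the past, \eqref{repv} shows that this equals
$-\bb E_\omega[\nabla_bw_s\nabla_bv_s]$.
\end{proof}

The energy bound \eqref{apriori} controls only the first moment of $J_b$. A central limit
theorem requires more than two moments, and therefore more than four moments of the
gradients. The next proposition provides them.

\begin{proposition}\label{moment}
There is $q>2$ such that $\sup_NN^{-d}\sum_{b\in\bb B_N}E|J_b|^q<\infty$.
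\end{proposition}

\begin{proof}
Let $p>2$ be given by Lemma \ref{parabolic}, and let $p'<2$ be its conjugate exponent. Since
$v$ and $w$ are bounded, Lemma \ref{gradient} gives, for $b=(x,i)$,
\[
|J_b|\le C\Lambda_N(x)^2\,\bb E_\omega\Theta(x),\qquad
\Theta=\int_0^t\big(1+\mc M(L_Nw_s)\big)^{1/2}\big(1+\mc M(L_Nv_s)\big)^{1/2}ds .
\]
Here $\Lambda_N(x)$ depends only on $\omega$ and has bounded moments of all orders, and $\mc M$
is the maximal operator \eqref{maximal}, which is bounded in $L^p$. Define
\[
k_1(s)=s\big(1+\|L_Nw_s\|_p\big),\qquad k_2(s)=(t-s)\big(1+\|L_Nv_s\|_p\big).
\]
By Lemma \ref{parabolic}(ii), $k_1$ and $k_2$ are bounded in $L^p(0,t)$ for every trajectory.
The inequalities of Minkowski and Schwarz, followed by H\"older's inequality with exponents
$p',2p,2p$, give
\[
\|\Theta\|_p\le C\int_0^t\frac{k_1(s)^{1/2}k_2(s)^{1/2}}{\sqrt{s(t-s)}}\,ds
\le C\Big(\int_0^t\big(s(t-s)\big)^{-p'/2}ds\Big)^{1/p'} .
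\]
The last integral is finite because $p'<2$. Thus $\|\bb E_\omega\Theta\|_p\le C$ for every
$\omega$. One more application of H\"older's inequality proves the claim for any $q\in(2,p)$.
\end{proof}

\begin{proposition}\label{Jlimit}
As $N\to\infty$,
\[
\frac1{N^d}\sum_{b\in\bb B_N}E\big[\big(J_b-K_b:\Psi_b\otimes\Psi_b\big)^2\big]\to0 .
\]
\end{proposition}

\begin{proof}
By Theorem \ref{key}, the bounds \eqref{corr} and \eqref{apriori}, and the Schwarz inequality,
\[
\frac1{N^d}\sum_{b\in\bb B_N}\Big|J_b-\int_0^t\nabla_b\alpha_s^N\,\nabla_bH_s^N\,ds\Big|\to0
\]
for almost every $\omega$. This expression is bounded, so it also tends to $0$ in $L^1(P)$. By
Lemma \ref{twoscale} and dominated convergence in $s$, we may replace the integral by
\[
\int_0^t\big(\Psi_b\cdot\nabla\alpha_s(x/N)\big)\big(\Psi_b\cdot\nabla H_s(x/N)\big)ds
=K_b:\Psi_b\otimes\Psi_b .
\]
Hence $J_b-K_b:\Psi_b\otimes\Psi_b$ tends to $0$ in $L^1$ of the product of $P$ with the uniform
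measure on $\bb B_N$. Its square is uniformly integrable, by Proposition \ref{moment} and
because $\Psi$ is stationary with a finite fourth moment.
\end{proof}

We can now prove the theorem. The variable $\mc Z_t^N(G)$ has mean zero and depends only on the
conductances of $\bb B_N$. It is therefore the sum over $b\in\bb B_N$ of
\[
\Delta_b=E[\mc Z_t^N(G)|\mc F_b]-E[\mc Z_t^N(G)|\mc F_{b-}].
\]
As a function of $\omega_b$, the increment $\Delta_b$ has $\pi$-mean zero, and by Lemma
\ref{sens} its derivative is $-N^{-d/2}E[J_b|\mc F_b]$. It follows that
\[
\Delta_b+N^{-d/2}K_b:D_b
=-N^{-d/2}\,I_b\,E\big[J_b-K_b:\Psi_b\otimes\Psi_b\,\big|\,\mc F_b\big].
\]
These variables are martingale differences, hence orthogonal. Since $I_b$ is bounded on
$L^2(P)$, Proposition \ref{Jlimit} gives \eqref{strong}.

It remains to show that, for any continuous matrix-valued $K$, the sum of the martingale
differences $\xi_b=N^{-d/2}K_b:D_b$ is asymptotically Gaussian. The $D_b$ are stationary and
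square integrable, so $E\max_b\xi_b^2\to0$. Approximating $K$ by functions which are constant on
small cubes, we deduce from the ergodic theorem that $\sum_b\xi_b^2\to\int\mc Q(K,K)$ in
$L^1(P)$. By the central limit theorem for martingale arrays \cite[Theorem 3.2]{HH},
$\sum_b\xi_b$ converges to a centered Gaussian variable with this variance. Taking
$K=\sum_kK_{t_k,G_k}$ ends the proof of Theorem \ref{disorder}.

\subsection{Proof of Corollary \ref{cor}}
Let $m$ and $\sigma^2$ be the mean and the variance of $\pi$, and let
$W(r)=\int_{y>r}(y-m)\pi(dy)$. For continuous $F$, Fubini's theorem gives
\[
\int IF(r)\,(r-m)\,\pi(dr)=\int F(r)W(r)\,dr .
\]
The left side is a bounded functional of $F\in L^2(\pi)$, so $W\,dr=h\,d\pi$ for some
$h\in L^2(\pi)$. The function $W$ is positive between the endpoints of the support of $\pi$, and
$\pi$ has a density, so $h>0$ $\pi$-almost everywhere. Therefore the matrix
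\[
\sum_iE\big[(\omega_{(0,i)}-m)D_{(0,i)}\big]
=\sum_iE\big[h(\omega_{(0,i)})\Psi_{(0,i)}\otimes\Psi_{(0,i)}\big]
\]
has positive trace. The right side is invariant under reflections and permutations of the
coordinates, so it equals $c_1\mathrm{Id}$ with $c_1>0$. For the same reason
$A=c_2\mathrm{Id}$. By the Schwarz inequality, $(c_1\tr K)^2\le d\sigma^2\mc Q(K,K)$, and so
$\Var\mc Z_t(G)\ge c\,(\int\tr K)^2$.

By \eqref{pde} and \eqref{back}, the integral $\int H_s\,\partial_s\rho_s$ does not depend on
$s$. Hence
\[
c_2\int\tr K=\int_0^t\!\!\int\nabla H_s\cdot A\nabla\alpha_s\,ds
=-\int_0^t\!\!\int H_s\,\partial_s\rho_s\,ds=-t\int G\,\partial_t\rho_t ,
\]
which proves the lower bound.

Suppose that a sequence $c_N$ as in the statement exists. We use twice the following fact: if
random variables $V_N$ and $V_N+a_N$ both converge in law, then the constants $a_N$ converge.
By Theorem \ref{quenched}, there are deterministic $c_N'$ such that $\mc Z_t^N(G)+c_N'$
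converges almost surely. By Theorem \ref{disorder}, $c'_N$ converges, so $\mc Z_t^N(G)$
converges almost surely. On the other hand, $E[D_bF]=0$ whenever $F$ does not depend on
$\omega_b$. Thus \eqref{strong} shows that $\mc Z_t^N(G)\to0$ weakly in $L^2(P)$. The almost sure
limit must then be $0$, which contradicts $\Var\mc Z_t(G)>0$.

\section{Homogenization of second class particles}\label{s5}

In this section we prove Theorem \ref{key}. The difficulty is to show that the coefficient
$\gamma(\eta_s(x))$ in \eqref{v} and \eqref{w} averages to $\phi'(\rho_s)$. In general this is
not its mean under the local equilibrium, since the walk spends more time where the
coefficient is small. We avoid computing the average, and identify the weak limits of $v$ and
$w$ from Proposition \ref{hydro}. Let $\vartheta\in(0,1)$ be the exponent in Lemma
\ref{parabolic}(iii).

\begin{lemma}\label{weakv}
For every $s\le t$ and every smooth $\psi$,
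$\ \bb E_\omega\big|\<\psi,v_s\>-\int\psi H_s\big|\to0$.
\end{lemma}

\begin{proof}
By linearity we may assume $\psi>0$. Let $x_1,x_2,\dots$ be independent sites with law
proportional to $\psi$, independent of $\eta$. On the interval $[s,t]$ define $\eta^0=\eta$ and
$\eta^j=\eta^{j-1}+\delta_{X^j}$, where $X^j$ is a second class particle for $\eta^{j-1}$ started
from $x_j$ at time $s$. Each $\eta^j$ is a zero-range process. Let $v^j$ solve \eqref{v} with
$\eta^j$ in place of $\eta$. Then
\[
\bb E\big[G(X_t^j)\,\big|\,\eta^0,\dots,\eta^{j-1}\big]=\frac{\<\psi,v_s^{j-1}\>}{\<\psi,1\>}.
\]
At every time, $\eta^{j-1}$ and $\eta$ differ at fewer than $j$ sites. By Lemma
\ref{parabolic}(iii), $\|v_s^{j-1}-v_s\|_1\le C(j/N^d)^\vartheta$, and so
\begin{equation}\label{each}
\Big|\bb E\big[G(X_t^j)\,\big|\,\eta\big]-\frac{\<\psi,v_s\>}{\<\psi,1\>}\Big|
\le C\Big(\frac j{N^d}\Big)^\vartheta .
\end{equation}
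The conditioning here is on the whole trajectory of $\eta$.

Fix $\varepsilon\in(0,1)$, and let $n$ be an independent Poisson variable of mean
$\varepsilon N^d\<\psi,1\>$. Summing \eqref{each} over $j\le n$, we obtain for
$N^d\ge1/\varepsilon$
\begin{equation}\label{response}
\Big|\bb E\big[\<G,\eta_t^n-\eta_t\>\,\big|\,\eta\big]-\varepsilon\<\psi,v_s\>\Big|
\le C\,\bb E\big[(n/N^d)^{1+\vartheta}\big]\le C\varepsilon^{1+\vartheta}.
\end{equation}
The configuration $\eta_s^n$ is obtained by adding to $\eta_s$ independent Poisson numbers of
particles, with means $\varepsilon\psi(x/N)$. By Appendix \ref{A2} it satisfies the hypotheses of
Proposition \ref{hydro}, with profile $\rho_s+\varepsilon\psi$. Let $\rho+\varrho$ be the solution
of \eqref{pde} on $[s,t]$ with this initial datum. Then $\<G,\eta_t^n-\eta_t\>$ converges in $L^1$
to the constant $\int G\varrho_t$, and so does its conditional expectation.

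The function $\varrho$ solves $\partial_r\varrho=\mc A(c\varrho)$ for some $c$ with values in
$[\kappa,\kappa^{-1}]$, and its mean is $\bar\varrho=\varepsilon\int\psi$. Testing this equation
with $(-\mc A)^{-1}(\varrho-\bar\varrho)$ gives $\int_s^t\int\varrho_r^2\,dr\le C\varepsilon^2$.
Hence, by \eqref{back},
\[
\int G\varrho_t-\varepsilon\int\psi H_s
=\int_s^t\!\!\int\big[\phi(\rho_r+\varrho_r)-\phi(\rho_r)-\phi'(\rho_r)\varrho_r\big]\mc AH_r\,dr
=O(\varepsilon^2).
\]
Dividing \eqref{response} by $\varepsilon$, we conclude that
\[
\limsup_{N\to\infty}\bb E_\omega\Big|\<\psi,v_s\>-\int\psi H_s\Big|\le C\varepsilon^\vartheta .
\]
Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{weakw}
For every smooth $\psi$,
$\ \int_0^t\bb E_\omega\big|\<\psi,w_s\>-\int\psi\alpha_s\big|^2ds\to0$.
\end{lemma}

\begin{proof}
By \eqref{repw} with $F=1$, the variables $\<\psi,w_s\>$ and $\<\psi,g(\eta_s)\>$ have the same
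mean. In view of Proposition \ref{hydro}, it is enough to show that their second moments differ
by $o(1)$, uniformly in $s$.

We use the notation of the proof of Lemma \ref{repr}. Let $X$ be a second class particle for
$\zeta$ started at $x$, and let $X'$ be a second class particle for $\zeta+\delta_X$ started at
$y$. As in \eqref{fs},
\[
f_s(\eta+\delta_x+\delta_y)=\mathbf E_\eta\big[f_0(\zeta_s)\alpha_0(X_s)\alpha_0(X_s')\big]
\le Cf_s(\eta).
\]
For $x\ne y$ we have
$\bb E_\omega[g(\eta_s(x))g(\eta_s(y))]=\sum_\eta\nu(\eta)f_s(\eta+\delta_x+\delta_y)$. For $x=y$
both sides are bounded. Therefore
\[
\bb E_\omega\<\psi,g(\eta_s)\>^2=\frac1{N^{2d}}\sum_{x,y}\psi(x)\psi(y)\sum_\eta\nu(\eta)\,
\mathbf E_\eta\big[f_0(\zeta_s)\alpha_0(X_s)\alpha_0(X_s')\big]+O(N^{-d}).
\]
Given $\zeta$ and $X$, the expectation of $\alpha_0(X'_s)$ is $z_0'(y)$, where $z'$ solves the
same equation as $z$ with $\zeta+\delta_X$ in place of $\zeta$. The two coefficients differ at one
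site at most, so $\|z_0'-z_0\|_1\le CN^{-d\vartheta}$ by Lemma \ref{parabolic}(iii). Replace $z'$
by $z$, and then average over $X$ given $\zeta$. The right side becomes
\[
\sum_\eta\nu(\eta)\,\mathbf E_\eta\big[f_0(\zeta_s)\<\psi,z_0\>^2\big]+O(N^{-d\vartheta}).
\]
By time reversal, the sum equals $\bb E_\omega\<\psi,w_s\>^2$.
\end{proof}

We now pass from weak convergence to convergence in energy. By ellipticity and the discrete
Plancherel identity, for any $f$ on $\bb T_N^d$ and $1\le M<N/2$,
\[
\|f\|_2^2\le\sum_{k\in\bb Z^d,\,|k|\le M}\big|\<f,e^{2\pi ik\,\cdot}\>\big|^2+CM^{-2}\mc E(f).
\]
Apply this to $v_s-H_s$ and to $w_s-\alpha_s$, which are bounded and have bounded energy by
\eqref{apriori}. Letting $N\to\infty$ and then $M\to\infty$, we deduce from the two lemmas that
\[
\bb E_\omega\|v_s-H_s\|_2^2\to0\quad\text{for every }s,\qquad
\int_0^t\bb E_\omega\|w_s-\alpha_s\|_2^2\,ds\to0 .
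\]
Finally, let $f_s$ be $v_s-H_s^N$ or $w_s-\alpha_s^N$. Then
\[
\bb E_\omega\int_0^t\mc E(f_s)\,ds\le\Big(\bb E_\omega\int_0^t\|f_s\|_2^2\,ds\Big)^{1/2}
\Big(\bb E_\omega\int_0^t\|L_Nf_s\|_2^2\,ds\Big)^{1/2}.
\]
The first factor tends to $0$ because $\omega$ admits homogenization. The second is bounded by
\eqref{corr} and \eqref{apriori}. This proves Theorem \ref{key}.

\appendix
\section{Some properties of $\eta_t$}

\subsection{Second class particles}\label{A1}
Let $\zeta$ be a zero-range process. A second class particle for $\zeta$ is a process $X$ which,
given the trajectory of $\zeta$, is a Markov chain with generator $\gamma(\zeta_r(x))L_N$ at time
$r$. The pair $(\zeta,X)$ is then a Markov chain, and
\begin{align*}
(\mc L_NF)(\eta+\delta_x)&=\mc L_N\big[F(\cdot+\delta_x)\big](\eta)\\
&\quad+\gamma(\eta(x))N^2\sum_{y\sim x}\omega_{xy}\big[F(\eta+\delta_y)-F(\eta+\delta_x)\big].
\end{align*}
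This identity shows that $\zeta+\delta_X$ is again a zero-range process. In particular the
process is attractive; see \cite[Chapter 2]{KL}.

\subsection{Stochastic domination}\label{A2}
Let $\bar\nu_\beta$ be the product of copies of $\nu_\beta$. By attractiveness, domination by
$\bar\nu_\beta$ is preserved in time, and it gives uniform bounds on all the moments of
$\eta_t(x)$. It holds for $\mu_N$ with $\beta=\max\alpha_0$. If $\mu$ is dominated by
$\bar\nu_\beta$, its relative entropy satisfies
\[
H(\mu|\bar\nu_\beta)\le E_\mu[-\log\bar\nu_\beta(\eta)]
\le C\sum_xE_\mu[1+\eta(x)^2]\le CN^d .
\]

Adding independent Poisson variables with means at most $c$ preserves domination, at the price
of increasing $\beta$. Indeed, let $\lambda$ be the convolution of $\nu_\beta$ with the Poisson law
of mean $c$. From $j\nu_\beta(j)\le(\beta/\kappa)\nu_\beta(j-1)$ we get
$(k+1)\lambda(k+1)\le(\beta/\kappa+c)\lambda(k)$. Thus $g(k+1)\lambda(k+1)\le\beta'\lambda(k)$ with
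$\beta'=(\beta/\kappa+c)/\kappa$. The ratio $\lambda/\nu_{\beta'}$ is therefore non-increasing, and
$\lambda$ is dominated by $\nu_{\beta'}$.

\subsection{A Poincar\'e inequality}
The measure $\nu_\beta$ is reversible for the chain on $\bb N_0$ with birth rate $\beta$ and death
rate $g$. Two copies at distance one can be coupled so that they stay at distance one until they
merge, which happens at rate at least $\kappa$. Lipschitz constants thus decay like
$e^{-\kappa t}$ under the semigroup, and by the spectral theorem the gap is at least $\kappa$. By
tensorization,
\begin{equation}\label{poincare}
\Var_{\mu_N}(F)\le\frac{\|\alpha_0\|_\infty}{\kappa}
\sum_xE_{\mu_N}\big[(F(\eta+\delta_x)-F(\eta))^2\big].
\end{equation}

\section{Functional analysis on $\bb T_N^d$}

\subsection{Parabolic estimates}
The next lemma is stated for forward equations. It applies to backward equations by reversing
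time.

\begin{lemma}\label{parabolic}
There are $p>2$, $\vartheta\in(0,1)$ and $C$, depending only on $d,\kappa,T$, with the following
property. Let $t\le T$, let $a:[0,t]\times\bb T_N^d\to[\kappa,\kappa^{-1}]$ be measurable, and let
$\partial_sz=aL_Nz$. Then:
\begin{itemize}
\item[(i)] $\|z_s\|_\infty\le\|z_0\|_\infty$ and
$\mc E(z_s)+2\kappa\int_0^s\|L_Nz_r\|_2^2dr\le\mc E(z_0)$ for all $s\le t$;
\item[(ii)] $\int_0^ts^p\|L_Nz_s\|_p^p\,ds\le C\|z_0\|_\infty^p$;
\item[(iii)] if $z'$ solves the equation with another such coefficient $a'$ and $z_0'=z_0$, then
\[
\|z_t'-z_t\|_1\le C\,\mc E(z_0)^{1/2}\Big(\int_0^t\|a_s'-a_s\|_1\,ds\Big)^\vartheta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the maximum principle and from
$\frac d{ds}\mc E(z_s)=-2\<L_Nz_s,a_sL_Nz_s\>$.

Write $|\cdot|_q$ for the norm of $L^q([0,t]\times\bb T_N^d)$. We claim that there is $p>2$ such
that, for $q=p$ and $q=p'$,
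\begin{equation}\label{maxreg}
\partial_sy=aL_Ny+h,\quad y_0=0\qquad\Longrightarrow\qquad
|L_Ny|_q+|\partial_sy|_q\le C|h|_q .
\end{equation}
Let $\mc Rh=\kappa^{-1}L_Ny$, where $y$ is the solution for the constant coefficient
$a=\kappa^{-1}$. Testing the equation with $L_Ny$ shows that $\mc R$ has norm at most $1$ in $L^2$.
By Lamberton's theorem \cite{Lam}, the generator of a symmetric Markov semigroup on a
$\sigma$-finite measure space has maximal $L^q$ regularity for $1<q<\infty$. This means that
$\mc R$ is bounded in $L^q$. The bound is uniform in $N$ and $\omega$, since the theorem can be
applied to the disjoint union of any sequence of weighted tori. By the Riesz--Thorin theorem, we
can choose $p>2$ so close to $2$ that $(1-\kappa^2)\|\mc R\|_{L^q\to L^q}\le1-\kappa^2/2$ for
$q=p,p'$. For a general coefficient,
\[
\kappa^{-1}L_Ny=\mc R\big(h+(\kappa a-1)\kappa^{-1}L_Ny\big),\qquad|\kappa a-1|\le1-\kappa^2,
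\]
and \eqref{maxreg} follows.

For (ii), apply \eqref{maxreg} with $q=p$ to $y_s=sz_s$, for which $h=z$. For (iii), note that
$y=z'-z$ solves the equation with coefficient $a'$ and $h=(a'-a)L_Nz$. Put
$\vartheta=1/p'-1/2$. Then
\[
\|y_t\|_1\le C|\partial_sy|_{p'}\le C|a'-a|_{1/\vartheta}\,|L_Nz|_2
\le C|a'-a|_1^\vartheta\,\mc E(z_0)^{1/2}.\qedhere
\]
\end{proof}

\subsection{A pointwise bound on gradients}
From now on the conductances are independent and identically distributed. Let $B_R(x)$ be the
lattice cube of center $x$ and radius $R$, and let $[f]_{R,x}$ be the square root of the average
of $f^2$ over $B_R(x)$. Define
\begin{equation}\label{maximal}
\mc Mf(x)=\max_{1\le R\le N/4}[f]_{R,x}.
\end{equation}
By the Hardy--Littlewood inequality, $\|\mc Mf\|_p\le C\|f\|_p$ for $p>2$.

We use the following result on $\bb Z^d$, $d\ge2$, which is \cite[Theorem 2(iii)]{AD} with $k=0$.
There is a random radius $R_*\ge1$, with a finite stretched exponential moment, such that if
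$R\ge2R_*$ and $f$ is $\omega$-harmonic in $B_R(0)$, then
\[
\inf_{c\in\bb R}[f-c]_{r,0}\le C\,\frac rR\,[f]_{R,0}\qquad\text{for }R_*\le r\le R/2 .
\]
Take $r=R_*$, and use a trivial bound when $R<2R_*$. We find that, for all $R\ge1$ and all $f$
harmonic in $B_R(0)$,
\begin{equation}\label{lip}
\max_{y\sim0}|f(y)-f(0)|\le\Lambda R^{-1}[f]_{R,0},\qquad\Lambda=CR_*^{1+d/2}.
\end{equation}
In $d=1$ a harmonic function has constant flux, and \eqref{lip} holds with a constant $\Lambda$.

On the torus, let $\Lambda_N(x)\ge1$ be the smallest constant for which \eqref{lip} holds around
$x$ for all $R\le N/4$. It depends only on the bonds touching $B_{N/4}(x)$, whose conductances
have the same joint law as in $\bb Z^d$. Hence every moment of $\Lambda_N(x)$ is bounded uniformly
in $N$ and $x$.

\begin{lemma}\label{gradient}
If $\|f\|_\infty\le1$, then for every $b=(x,i)\in\bb B_N$,
\[
|\nabla_bf|\le C\Lambda_N(x)\big(1+\mc M(L_Nf)(x)\big)^{1/2}.
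\]
\end{lemma}

\begin{proof}
Put $m=\mc M(L_Nf)(x)$, and let $R=2^J\le N/4$. For $0\le j\le J$, let $f_j$ be harmonic in
$B_{2^j}(x)$ and equal to $f$ elsewhere. The energy estimate and Poincar\'e's inequality give
\[
[f-f_j]_{2^j,x}\le C(2^j/N)^2m .
\]
In particular $|\nabla_b(f-f_0)|\le Cm/N$. The function $f_{j+1}-f_j$ is harmonic in
$B_{2^j}(x)$, so \eqref{lip} yields $|\nabla_b(f_{j+1}-f_j)|\le C\Lambda_N(x)2^jm/N$. By
\eqref{lip} and the maximum principle, $|\nabla_bf_J|\le\Lambda_N(x)N/R$. Adding these bounds,
\[
|\nabla_bf|\le C\Lambda_N(x)\Big(\frac NR+\frac RN\,m\Big).
\]
Since $m\le CN^2$, we may choose $R$ comparable to $N(1+m)^{-1/2}$.
\end{proof}

\subsection{Gradients of corrected functions}
The last lemma is standard in homogenization. We include a proof for the periodized environment.

\begin{lemma}\label{twoscale}
For every smooth $G$,
\[
\lim_{N\to\infty}\frac1{N^d}\sum_{b=(x,i)\in\bb B_N}
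E\big[\big(\nabla_bG^N-\Psi_b\cdot\nabla G(x/N)\big)^2\big]=0 .
\]
Moreover, $\Psi_b\in L^4(P)$.
\end{lemma}

\begin{proof}
Given $\varepsilon\in(0,1)$, choose a bounded local function $h$ with values in $\bb R^d$ such that
$\Psi^\varepsilon_{(x,i)}=e_i+h\circ\tau_{x+e_i}-h\circ\tau_x$ is within $\varepsilon$ of
$\Psi_{(x,i)}$ in $L^2(P)$. For $x\in\bb T_N^d$ put
\[
\hat G(x)=G(x/N)+N^{-1}h(\tau_x\omega)\cdot\nabla G(x/N).
\]
Then $\nabla_b\hat G=\Psi_b^\varepsilon\cdot\nabla G(x/N)+O(1/N)$, except on the $O(N^{d-1})$ bonds
which wrap around the torus, where $\nabla_b\hat G=O(1)$. These error terms may depend on
$\varepsilon$. It follows that
\[
\limsup_{N\to\infty}E\,\mc E(\hat G)\le\int\nabla G\cdot A\nabla G+C\varepsilon .
\]
On the other hand,
\[
\mc E(G^N-\hat G)=\<-L_NG^N,G^N-2\hat G\>+\mc E(\hat G),
\]
and the first term on the right converges to $-\int\nabla G\cdot A\nabla G$, boundedly and almost
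surely. Thus $\limsup_NE\,\mc E(G^N-\hat G)\le C\varepsilon$, which proves the first claim.

By \eqref{corr} and Lemma \ref{gradient}, $E|\nabla_bG^N|^4\le C$. Together with the first claim,
this gives $\int E[\min(|\Psi_{(0,i)}\cdot\nabla G|,M)^4]\le C$ for every $M$. Let $M\to\infty$ and
take $G(u)=\sin(2\pi u_j)$, $j=1,\dots,d$.
\end{proof}

\end{document}
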